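\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LE}{\mathrm{LE}}
\newcommand{\eps}{\varepsilon}

\title{Intersections of Loop-Erased Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We carry an idea from incentive-compatible selection, the first intersection of two independent random paths, over to the loop-erased random walk. Lyons, Peres and Schramm proved that two independent copies of a transient Markov chain which meet infinitely often still do so after the loops of one of them are erased. They asked whether the loops of both may be erased. We show that the answer is no, even for simple random walk on a strongly connected directed graph of bounded degree. In $\ZZ^3$, a positive answer would imply that the growth exponent $\beta$ of the loop-erased walk is at least $3/2$. We prove that $\beta\ge 4/3$. The best earlier lower bound known to us is $\beta>1$.
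\end{abstract}

\section{Introduction}

The loop-erased random walk is what remains of a random walk when its cycles are removed as they form \cite{Law80}. Much of its theory concerns whether two paths meet. Let $X$ and $Y$ be independent transient Markov chains with the same transition probabilities, and write $\LE$ for loop erasure. Lyons, Peres and Schramm \cite{LPS} proved that if $X$ and $Y$ almost surely have infinitely many common vertices, then so do $\LE(X)$ and $Y$. They asked whether the same holds for $\LE(X)$ and $\LE(Y)$.

This question is tied to another one: how long is the loop-erased walk in three dimensions? Up to distance $n$ it makes $n^{\beta+o(1)}$ steps on average \cite{Shi18}, and it visits a vertex $x$ with probability $|x|^{\beta-3+o(1)}$ \cite{LS19}. So two independent copies can meet infinitely often only if $\beta\ge3/2$. Simulations give $\beta\approx1.624$ \cite{Wil10}, while the rigorous range has been $1<\beta\le5/3$ \cite{Law99}.

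A small network shows how the second erasure can destroy an intersection.

\begin{center}
\begin{tikzpicture}[line width=0.3mm, v/.style={circle,draw,inner sep=0pt,minimum size=17pt}]
\node[v] (a) at (0,0) {$a$}; \node[v] (b) at (2,0) {$b$};
\node[v] (v) at (0,1.6) {$v$}; \node[v] (d) at (2,1.6) {$\partial$};
\draw[->] (a) to[bend left=20] node[left] {$1$} (v);
\draw[->] (v) to[bend left=20] node[right,pos=0.65] {$1$} (a);
\draw[->] (a) -- node[below] {$\eps$} (b);
\draw[->] (b) -- node[above right] {$1$} (v);
\draw[->] (b) -- node[right] {$\eps$} (d);
\draw[->] (v) -- node[above] {$\eps^2$} (d);
\node at (1,-0.8) {$H$};
\begin{scope}[xshift=4.5cm]
\node[v] (a) at (0,0) {$a$}; \node[v] (b) at (2,0) {$b$};
\node[v] (v) at (0,1.6) {$v$}; \node[v] (d) at (2,1.6) {$\partial$};
\draw[->] (a) -- (v); \draw[->] (b) -- (v); \draw[->] (v) -- (d);
\node at (1,-0.8) {$T_1$};
\end{scope}
\begin{scope}[xshift=9cm]
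\node[v] (a) at (0,0) {$a$}; \node[v] (b) at (2,0) {$b$};
\node[v] (v) at (0,1.6) {$v$}; \node[v] (d) at (2,1.6) {$\partial$};
\draw[->] (v) -- (a); \draw[->] (a) -- (b); \draw[->] (b) -- (d);
\node at (1,-0.8) {$T_2$};
\end{scope}
\end{tikzpicture}
\end{center}

A walk in $H$ chooses out-edges in proportion to their weights and stops at $\partial$. Its loop erasure is distributed as a branch of a random spanning tree \cite{Wil96}. As $\eps\to0$, this tree is $T_1$ or $T_2$ with equal probabilities. In each tree the branches from $a$ and $b$ meet before $\partial$. However, the branch from $a$ in $T_1$ misses the branch from $b$ in $T_2$. Thus two independent loop-erased walks meet with probability only $3/4$ in the limit.

Our starting point is the \emph{Two Path} mechanism of Babichenko, Dean and Tennenholtz \cite{BDT}. To find an influential user in a network, they run two independent random paths and select the first vertex at which the paths meet. We use two features of their analysis. First, on a tree the selection probabilities add up to one, and each is at most the square of the probability that a single path visits the vertex. Hence some vertices must be visited often. Second, when visits are rare, a vertex is reached by one path long before it is reached by both. This is why the mechanism fails on unbalanced forests.

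Since loop-erased walks are branches of a random tree, it is natural to run the mechanism in that tree. There are two difficulties.
\begin{itemize}
\item Two branches of one random tree are dependent. How much more often can they meet than branches of two independent trees?
\item The square bound holds in each tree separately. Averaging it gives a second moment, whereas $\beta$ is defined by a first moment.
\end{itemize}
For the first, we build a network with many potential meeting places, each of which is open in a given tree with a small probability $\delta$. A place is then open in two independent trees with probability only $\delta^2$. For the second, we observe that the first intersection is the centre of three disjoint arms. Any two of them form a single loop-erased path, and two applications of the Cauchy--Schwarz inequality bound the triple in terms of the three pairs.

We obtain the following results. Theorem~\ref{thm:no} answers the question of Lyons, Peres and Schramm in the negative. Proposition~\ref{prp:arms} gives the inequality that replaces the square bound. From it we derive Theorem~\ref{thm:growth}, which states that the loop-erased walk in $\ZZ^3$ makes at least $cn^{4/3}$ steps on average up to distance $n$. Corollary~\ref{cor:dim} lists the consequences for the scaling limit and for the uniform spanning tree. Our counterexample is not reversible. We do not decide the question for reversible chains or for $\ZZ^3$, and we do not reach the bound $\beta\ge3/2$.

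\subsection{Related work}

The paper draws on two lines of research, one on intersections and one on growth.

\subsubsection{Intersections of random paths}
The Two Path mechanism was analysed in \cite{BDT} on acyclic networks, where there are no loops to erase. For general Markov chains the closest work is \cite{LPS}. Its proof combines the second moment method with an exchange of the two continuations at a common vertex, and our Lemma~\ref{lem:meet} is a local version of that argument. Lawler \cite{Law98} proved that in $\ZZ^4$ two independent loop-erased walks do meet infinitely often. The link with spanning trees is due to Pemantle \cite{Pem} and, for directed networks, to Wilson \cite{Wil96}. In Lemma~\ref{lem:gadget} we identify the heaviest trees by a nested family of cuts, as in the duality for optimum arborescences \cite{Ful}.

\subsubsection{The growth exponent}
In two dimensions the exponent is $5/4$, by a theorem of Kenyon \cite{Ken}. In three dimensions its existence was proved by Shiraishi \cite{Shi18}, and sharp one-point estimates by Li and Shiraishi \cite{LS19}. The bounds $1<\beta\le5/3$ are Lawler's \cite{Law88,Law99}. His upper bound also rests on counting a distinguished intersection of two paths. The two inequalities in our Proposition~\ref{prp:arms} are classical in form: one is a case of Shearer's inequality for submodular functions \cite{CGFS}, and the other is the Loomis--Whitney inequality \cite{LW}. The new step is to apply them to the three arms at the first intersection.

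\section{The model}

\subsection{Networks and loop erasure}

A \emph{network} is a directed graph with finite degrees and positive edge weights. A \emph{random path} repeatedly follows an out-edge chosen with probability proportional to its weight, and stops only at a vertex with no out-edges. With equal weights it is the \emph{simple random walk}. We identify a path with its set of vertices when no confusion can arise.

\begin{definition}
Let $\omega$ be a path that visits every vertex finitely many times. Its \emph{loop erasure} $\LE(\omega)$ starts at the first vertex of $\omega$. The successor of a vertex $x$ in $\LE(\omega)$ is the vertex that follows the last visit of $\omega$ to $x$. If $\omega$ is finite, then $\LE(\omega)$ stops at the last vertex of $\omega$.
\end{definition}

This is the usual chronological erasure. For example, the loop erasure of $(a,b,c,a,d,b,e)$ is $(a,d,b,e)$.

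Suppose that the network is finite and has a \emph{sink} $\partial$, which has no out-edges and is reachable from every vertex. Two paths \emph{meet} if they share a vertex other than $\partial$. A \emph{tree} is a choice of one out-edge at every vertex other than $\partial$, with no cycle. The \emph{random tree} is drawn with probability proportional to the product of the weights of its edges. The \emph{branch} of $a$ is the path from $a$ to $\partial$ in the tree.

\begin{definition}
Let $X,Y$ be independent random paths from $a,b$. If $Y$ meets $\LE(X)$, their \emph{first intersection} is the first vertex of $Y$ that lies on $\LE(X)$.
\end{definition}

We use Wilson's theorem \cite{Wil96} in the following form. The branches of $a$ and $b$ in the random tree have the same joint law as the following two paths: $\LE(X)$, and the loop erasure of $Y$ up to its first visit to $\LE(X)$, continued along $\LE(X)$. So the first intersection is the vertex that the Two Path mechanism selects in the random tree when its paths start at $a$ and $b$.

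\subsection{The three-dimensional lattice}

Let $B(x,r)=\{y\in\ZZ^3:|y-x|<r\}$ and $B(r)=B(0,r)$. For $n\ge1$, run a simple random walk from $0$ until it leaves $B(n)$, and let $M_n$ be the number of steps of its loop erasure. The \emph{growth exponent} is
\[ \beta=\lim_{n\to\infty}\frac{\log \EE M_n}{\log n}. \]
The letters $c,C$ denote positive constants that may change from line to line.

A lattice path $\omega$ with $j$ steps has weight $w(\omega)=6^{-j}$. For $D\subseteq\ZZ^3$, let $G_D(x,y)$ be the total weight of the paths from $x$ to $y$ inside $D$, and let $G=G_{\ZZ^3}$. If $D$ is finite and $A\cap D=\{x_1,\dots,x_j\}$, put
\[ F_D(A)=\prod_{i=1}^{j}G_{D\setminus\{x_1,\dots,x_{i-1}\}}(x_i,x_i). \]
We need three standard facts, for which see \cite[Chapters 4 and 9]{LL}.

\begin{enumerate}
\item The product $F_D(A)$ does not depend on the order of the $x_i$. Its factors are at least one and increase with the domain. Therefore
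\begin{equation}\label{eq:chain}
F_D(A\cup A')=F_D(A)\,F_{D\setminus A}(A'),\qquad F_D(A)\le F_{D'}(A)\ \text{ for } D\subseteq D'.
\end{equation}
\item Call a path a \emph{$D$-path} if all its vertices, except possibly the last, lie in $D$. For every self-avoiding $D$-path $\eta$,
\begin{equation}\label{eq:weight}
\sum_{D\text{-paths }\omega:\ \LE(\omega)=\eta}w(\omega)=w(\eta)F_D(\eta).
\end{equation}
\item We have $c/(1+|x-y|)\le G(x,y)\le C/(1+|x-y|)$. Applying the strong Markov property on leaving or entering a ball, we get an absolute constant $K\ge2$ such that, for all $n,\rho\ge1$,
\begin{gather}
G_{B(Kn)}(x,y)\ge c/n\qquad\text{for } x,y\in B(n),\label{eq:green}\\
\Pr\big(\text{a walk from $y$ ever visits }B(x,\rho)\big)\le\frac{K\rho}{2|x-y|}\qquad\text{for }x\ne y.\label{eq:hit}
\end{gather}
\end{enumerate}

\section{Two paths in general networks}

In the network $H$ of the introduction, erasing the second path removes a quarter of the intersections. We now show that it can remove nearly all of them.

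\begin{theorem}\label{thm:no}
There is a strongly connected infinite directed graph, with all in-degrees and out-degrees at most two, and a vertex $o$ with the following property. Simple random walk on the graph is transient, and two independent such walks $X,Y$ from $o$ almost surely satisfy
\[ |X\cap Y|=\infty,\qquad |\LE(X)\cap\LE(Y)|<\infty. \]
\end{theorem}

The graph is assembled from finite pieces, which are supplied by the next lemma.

\begin{lemma}\label{lem:gadget}
For every integer $k\ge2$ there is a finite network $H_k$ with rational weights, a sink $\partial$, and $k$ vertices called entrances, such that $H_k-\partial$ is strongly connected and the following holds. If $X,Y$ are independent random paths from independent uniform entrances, then
\[ \Pr(X\text{ and }Y\text{ meet})\ge1-\frac1k,\qquad \Pr(\LE(X)\text{ and }\LE(Y)\text{ meet})\le\frac4k. \]
\end{lemma}

We derive the theorem first and prove the lemma afterwards.

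\begin{proof}[Proof of Theorem~\ref{thm:no}]
\emph{Step 1: joining the pieces.} For $r\ge1$ let $\Gamma_r=H_{2^r}-\partial$, and let $o$ be a vertex of $\Gamma_1$. Replace every edge from $\Gamma_r$ to its sink by edges to all the entrances of $\Gamma_{r+1}$, dividing its weight equally among them.

A random path goes through the pieces in order and spends a finite time in each, so it is transient. In every piece after the one in which it starts, it has the law of a random path from a uniform entrance. It never returns to an earlier piece, so the part of its loop erasure in $\Gamma_r$ is the loop erasure of its part in $\Gamma_r$. By Lemma~\ref{lem:gadget} and the Borel--Cantelli lemma, two independent paths almost surely meet in all but finitely many pieces, while their loop erasures meet in only finitely many. The pieces are finite, so both conclusions of the theorem hold in this network, from any starting vertices.

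\emph{Step 2: strong connectivity.} For every $r\ge2$ add one edge from $\Gamma_r$ to $\Gamma_{r-1}$. Give it a rational weight so small that a path started anywhere in $\Gamma_r$ leaves $\Gamma_r$ through this edge with probability at most $2^{-r}$. The network is now strongly connected.

Fix $r\ge2$. A path from $o$ almost surely reaches $\Gamma_r$. From that moment we couple it with a path in the network of Step 1, until it first uses a new edge. With probability at least $1-2^{1-r}$ it never uses one. In that case the two coupled paths have the same vertices, and the same loop erasure, in $\Gamma_r\cup\Gamma_{r+1}\cup\cdots$. So transience and the two conclusions hold with probability at least $1-2^{2-r}$. Since $r$ is arbitrary, they hold almost surely.

\emph{Step 3: bounded degrees.} Let $P$ be the transition matrix after Step 2, and call its states \emph{old} vertices. For an old vertex $x$, let $d$ be a common denominator of the numbers $P(x,y)$. Replace the out-edges of $x$ by a complete binary tree directed away from $x$, with at least $\max(d,2)$ leaves. Assign $dP(x,y)$ of the leaves to each $y$, and the remaining leaves to $x$ itself. Then, for every old $y$, join all the leaves assigned to $y$ to the vertex $y$ by a binary tree directed towards $y$. The resulting graph is strongly connected, and its in-degrees and out-degrees are at most two.

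Watched on the old vertices, simple random walk is the chain $P$ with extra pauses. It is therefore transient, and two independent walks have infinitely many common vertices.

Consider the last visit of the walk to an old vertex $x$. It is followed by a descent to a leaf assigned to some $y\ne x$. The vertices of this descent are never visited again, because they can be reached only through $x$. From the leaf there is a single route forward, and it leads to $y$. Hence the old vertices of the loop erasure are exactly those of the loop erasure of the chain $P$. Every other vertex of the loop erasure is in one of the two finite trees rooted at one of these old vertices. Counting each leaf with its outward tree, every new vertex belongs to just one old vertex. So the two loop erasures still have finitely many common vertices.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:gadget}]
Put $\delta=k^{-3}$ and $m=k^5$, and let $\eps>0$ be rational. The vertices are $a_1,\dots,a_m$ and $v_0,v_1,\dots,v_{m+1}$. The sink is $v_0$ and the entrances are $a_1,\dots,a_k$. For $j>m$ we write $a_j$ for the vertex $v_{m+1}$. The edges are as follows.
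\[
\begin{array}{lll}
a_i\to v_i\ \text{ and }\ v_i\to a_i, & \text{of weight } 1, & 1\le i\le m;\\[2pt]
a_i\to a_{i+k}, & \text{of weight } (1-\delta)\eps, & 1\le i\le m;\\[2pt]
v_i\to v_j, & \text{of weight } \delta\eps^{1+i-j}, & 0\le j<i\le m+1.
\end{array}
\]
Every vertex other than the sink can reach $v_{m+1}$, and $v_{m+1}$ can reach every vertex. So the connectivity requirements hold.

We first find the limit of the random tree as $\eps\to0$. Let $P_i=\{a_i,v_i\}$ for $1\le i\le m$, let $P_{m+1}=\{v_{m+1}\}$, and let $U_i=P_i\cup\dots\cup P_{m+1}$. Consider the list of $2(m+1)$ sets
\[ P_1,\dots,P_{m+1},\ U_1,\dots,U_{m+1}. \]
The power of $\eps$ in the weight of an edge equals the number of entries of this list that the edge leaves. Indeed, an edge inside $P_i$ leaves none, the edge $a_i\to a_{i+k}$ leaves only $P_i$, and the edge $v_i\to v_j$ leaves $P_i$ and $U_{j+1},\dots,U_i$. A tree leaves every set in the list at least once. So the power of $\eps$ in its weight is at least $2(m+1)$, with equality exactly when each set is left once.

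Take a tree with equality. For each $i\le m$ there are two possibilities.
\begin{itemize}
\item The tree contains $a_i\to v_i$ and an edge $v_i\to v_j$. We then call $i$ \emph{open}.
\item The tree contains $v_i\to a_i$ and $a_i\to a_{i+k}$.
\end{itemize}
Let $A\subseteq\{1,\dots,m\}$ be the set of open indices. Each $U_\ell$ is left once, so the intervals $(j,i]$ of the edges $v_i\to v_j$ in the tree partition $\{1,\dots,m+1\}$. Their right endpoints are the elements of $A\cup\{m+1\}$. Hence each such $v_i$ points to $v_j$, where $j$ is the largest element of $A\cup\{0\}$ below $i$.

Conversely, every $A\subseteq\{1,\dots,m\}$ defines in this way a tree $T(A)$, whose weight is
\[ \delta^{|A|+1}(1-\delta)^{m-|A|}\,\eps^{2(m+1)}. \]
So as $\eps\to0$ the random tree converges in distribution to $T(A)$, where each index is open independently with probability $\delta$.

The branch of an entrance $a_i$ in $T(A)$ runs through $a_i,a_{i+k},a_{i+2k},\dots$ until the first open index $\ell$ of this progression, and then moves to $v_\ell$. If there is no such index, it arrives at $v_\ell$ with $\ell=m+1$. It then visits $v_j$ for all open $j<\ell$, in decreasing order, and ends at the sink.

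In a single tree $T(A)$, all these branches visit $v_j$ for $j=\min(A\cup\{m+1\})$. By Wilson's theorem, the probability that $Y$ meets $\LE(X)$ tends to one as $\eps\to0$.

Now take independent trees $T(A)$, $T(A')$ and independent uniform entrances $a_i$, $a_{i'}$. The two branches can meet only in one of three cases.
\begin{itemize}
\item The entrances coincide. This has probability $1/k$.
\item Some index is open in both trees. This has probability at most $m\delta^2=1/k$.
\item The first branch reaches $v_{m+1}$. This has probability $(1-\delta)^{m/k}\le e^{-k}\le1/k$.
\end{itemize}
By Wilson's theorem again, the probability that $\LE(X)$ and $\LE(Y)$ meet has a limit of at most $3/k$. Every sufficiently small $\eps$ therefore gives the lemma.
\end{proof}

\section{Two paths in three dimensions}

Theorem~\ref{thm:no} shows that the bound $\beta\ge3/2$ cannot be obtained from an intersection theorem for all Markov chains. In this section we keep both paths in the same tree, where they are known to meet, and deduce a weaker bound.

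\begin{theorem}\label{thm:growth}
There is $c>0$ such that $\EE M_n\ge c\,n^{4/3}$ for all $n\ge1$. In particular, $\beta\ge4/3$.
\end{theorem}

The scaling limit of the loop-erased walk in $\ZZ^3$ \cite{Koz} almost surely has Hausdorff dimension $\beta$ \cite{Shi19}, and the uniform spanning tree of $\ZZ^3$ has spectral dimension $6/(3+\beta)$ \cite{ACHS}. This gives the following.

\begin{corollary}\label{cor:dim}
The scaling limit of the loop-erased walk in $\ZZ^3$ almost surely has Hausdorff dimension at least $4/3$. The uniform spanning tree of $\ZZ^3$ has spectral dimension at most $18/13$.
\end{corollary}

\subsection{The three arms of the first intersection}

Fix a finite set $D\subset\ZZ^3$. Random paths are now simple random walks stopped on leaving $D$, and the whole complement of $D$ plays the role of the sink. Write $F=F_D$, and fix $v\in D$.

An \emph{arm} is a self-avoiding $D$-path starting at $v$, possibly with no steps. It is \emph{inner} if it ends in $D$, and an \emph{exit} arm otherwise. Let $\cl{A}$ be the set of inner arms and $\cl{E}$ the set of exit arms. Two arms are \emph{disjoint} if they share only $v$. For pairwise disjoint arms put
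\[ W(\eta,\xi)=w(\eta)w(\xi)F(\eta\cup\xi),\qquad W(\eta,\xi,\zeta)=w(\eta)w(\xi)w(\zeta)F(\eta\cup\xi\cup\zeta), \]
and put $W=0$ otherwise. When an argument of $W$ is a set of arms, we sum over that set.

Reversing a path does not change its weight. So by \eqref{eq:weight}, $W(\cl{A},\cl{E})$ is the expected number of vertices whose branch in the random tree passes through $v$. In the terminology of \cite{BDT}, it is the expected influence of $v$.

\begin{proposition}\label{prp:arms}
\leavevmode
\begin{enumerate}
\item[(a)] Let $X,Y$ be independent random paths from $a,b\in D$, and let $\cl{A}_x$ be the set of inner arms ending at $x$. The first intersection equals $v$ with probability $W(\cl{A}_a,\cl{A}_b,\cl{E})$.
\item[(b)] For any three sets of arms $\cl{F}_1,\cl{F}_2,\cl{F}_3$,
\[ W(\cl{F}_1,\cl{F}_2,\cl{F}_3)^2\le W(\cl{F}_1,\cl{F}_2)\,W(\cl{F}_2,\cl{F}_3)\,W(\cl{F}_1,\cl{F}_3). \]
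\end{enumerate}
\end{proposition}

\begin{proof}
(a) Suppose that the first intersection is $v$. Then $\LE(X)$ is the reversal of some $\eta\in\cl{A}_a$ followed by some $\zeta\in\cl{E}$. The loop erasure of $Y$ up to its first visit to $v$ is the reversal of some $\xi\in\cl{A}_b$. These three arms are pairwise disjoint.

Conversely, fix three such arms. By \eqref{eq:weight}, $\LE(X)$ has the prescribed form with probability $w(\eta)w(\zeta)F(\eta\cup\zeta)$. Given this, apply \eqref{eq:weight} in the domain $D\setminus(\eta\cup\zeta)$. The path $Y$ first visits $\LE(X)$ at $v$, with the prescribed loop erasure, with probability $w(\xi)F_{D\setminus(\eta\cup\zeta)}(\xi)$. By \eqref{eq:chain}, the product of the two probabilities is $W(\eta,\xi,\zeta)$.

(b) By \eqref{eq:chain},
\begin{align*}
F(\eta\cup\xi\cup\zeta)&=F(\eta\cup\xi)F_{D\setminus(\eta\cup\xi)}(\zeta)\le F(\eta\cup\xi)F_{D\setminus\eta}(\zeta)=\frac{F(\eta\cup\xi)F(\eta\cup\zeta)}{F(\eta)},\\
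F(\eta\cup\xi\cup\zeta)&=F(\eta)F_{D\setminus\eta}(\xi\cup\zeta)\le F(\eta)F(\xi\cup\zeta).
\end{align*}
Multiplying the two lines gives
\[ W(\eta,\xi,\zeta)^2\le W(\eta,\xi)\,W(\xi,\zeta)\,W(\eta,\zeta). \]
Take square roots, and apply the Cauchy--Schwarz inequality first in $\zeta$ and then in the pair $(\eta,\xi)$:
\begin{align*}
W(\cl{F}_1,\cl{F}_2,\cl{F}_3)&\le\sum_{\eta\in\cl{F}_1,\ \xi\in\cl{F}_2}\sqrt{W(\eta,\xi)}\,\sqrt{W(\xi,\cl{F}_3)\,W(\eta,\cl{F}_3)}\\
&\le\sqrt{W(\cl{F}_1,\cl{F}_2)}\,\sqrt{W(\cl{F}_2,\cl{F}_3)\,W(\cl{F}_1,\cl{F}_3)}.\qedhere
\end{align*}
\end{proof}

\subsection{The length of the loop-erased walk}

From now on $D=B(R)$. We need a lower bound on the probability of a first intersection, and an upper bound on the weight of two arms.

\begin{lemma}\label{lem:meet}
There are constants $c>0$ and $\kappa\in(0,1/2]$ such that, for all large $R$, at least $cR^6$ pairs $(a,b)\in D^2$ have the following property. With probability at least $c$, independent random paths from $a$ and $b$ have a first intersection $v$ with $v\in B(R/2)$ and $|v-b|\ge\kappa R$.
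\end{lemma}

Fix this $\kappa$. For a given $v$, let $\cl{L}$ be the set of inner arms that end at distance at least $\kappa R$ from $v$.

\begin{lemma}\label{lem:pairs}
There is a constant $C$ such that, for all large $R$ and all $v\in B(R/2)$,
\[ W(\cl{A},\cl{E})\le C\,\EE M_{2R},\qquad W(\cl{A},\cl{L})\le CR^2\,\EE M_{2R}. \]
\end{lemma}

Given the two lemmas, the theorem takes a few lines.

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Let $R$ be large, and let $Z(v)=W(\cl{A},\cl{L},\cl{E})$, with the arms taken at $v$. By Proposition~\ref{prp:arms}(a) and Lemma~\ref{lem:meet},
\[ \sum_{v\in B(R/2)}Z(v)\ge cR^6. \]
We have $W(\cl{L},\cl{E})\le W(\cl{A},\cl{E})$. So by Proposition~\ref{prp:arms}(b) and Lemma~\ref{lem:pairs}, every $v\in B(R/2)$ satisfies
\[ Z(v)\le CR\,(\EE M_{2R})^{3/2}. \]
There are at most $CR^3$ such vertices. Hence $(\EE M_{2R})^{3/2}\ge cR^2$, which is the theorem for large $n=2R$. For bounded $n$ it holds after decreasing $c$, because $M_n\ge1$.
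\end{proof}

The first lemma follows the method of \cite{LPS}.

\begin{proof}[Proof of Lemma~\ref{lem:meet}]
Let $n=\lambda R$, where the constant $\lambda\le1/(2K)$ will be chosen at the end. For large $R$ there are at least $cn^6$ pairs $a,b\in B(n)$ with $|a-b|\ge n/2$. Fix one of them, and let $X,Y$ be the two paths.

Let $J$ be the number of pairs of times $(s,t)$ such that $X_s=Y_t$ and both $X[0,s]$ and $Y[0,t]$ lie in $B(Kn)$. By \eqref{eq:green},
\[ \EE J=\sum_z G_{B(Kn)}(a,z)\,G_{B(Kn)}(b,z)\ge cn. \]
Put $g_x(z,z')=G(x,z)G(z,z')+G(x,z')G(z',z)$. For $x\in B(Kn)$ we have $\sum_{z\in B(Kn)}G(x,z)^2\le Cn$, and hence $\sum_{z,z'\in B(Kn)}g_x(z,z')^2\le Cn^2$. The Markov property and the Cauchy--Schwarz inequality give
\[ \EE J^2\le\sum_{z,z'\in B(Kn)}g_a(z,z')\,g_b(z,z')\le Cn^2. \]
The constants in these two estimates do not depend on $\lambda$.

Take a pair $(s,t)$ counted by $J$, and write $\LE(X[0,s])=(L_0,\dots,L_q)$. Let $i$ be the least index such that $X$ visits $L_i$ at some time $\ge s$. Let $j$ be the least index such that $Y$ visits $L_j$ at some time $\ge t$. Both exist, since $X_s=Y_t=L_q$. Call the pair \emph{good} if $j\le i$.

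Given $X[0,s]$ and $Y[0,t]$, the two continuations are independent and have the same law. So the pair is good with conditional probability at least $1/2$. The number $J'\le J$ of good pairs therefore satisfies
\[ \Pr(J'>0)\ge\frac{(\EE J')^2}{\EE J'^2}\ge\frac{(\EE J)^2}{4\,\EE J^2}\ge c_1, \]
where $c_1>0$ does not depend on $\lambda$.

The path $X$ does not visit $L_0,\dots,L_{i-1}$ after time $s$, so $\LE(X)$ begins with $L_0,\dots,L_i$. If the pair is good, then $Y$ visits the vertex $L_j$, which lies in $\LE(X)\cap B(Kn)$. Thus, when $J'>0$, the first intersection $v$ exists and $Y$ visits $B(Kn)$ at or after its first visit to $v$.

It remains to exclude two events, using \eqref{eq:hit}. If $J'>0$ and $v\notin B(R/2)$, then $Y$ visits $B(Kn)$ after leaving $B(R/2)$. This has probability at most $K^2\lambda$. If $|v-b|<\kappa R$, then $X$ visits $B(b,\kappa R)$. For $\kappa R\ge1$ this has probability at most $K\kappa/\lambda$. Choose $\lambda$, and then $\kappa$, so that both bounds are at most $c_1/3$. The required event then has probability at least $c_1/3$.
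\end{proof}

For the second lemma we shorten one of the two arms and let the other escape to infinity.

\begin{proof}[Proof of Lemma~\ref{lem:pairs}]
Let $\rho=\kappa R/K$, and assume that $R$ is large enough for $\rho\ge1$. Let $\cl{S}$ be the set of arms contained in $B(v,\rho)$. They are all inner arms. Let $S$ be a simple random walk from $v$ that is never stopped. For an arm $\xi$, let $\theta_\xi$ be the first time $t\ge1$ at which $S_t\in\xi$ or $S_t\notin D$.

By \eqref{eq:chain}, disjoint arms satisfy $W(\eta,\xi)=w(\xi)F(\xi)\cdot w(\eta)F_{D\setminus\xi}(\eta)$. Apply \eqref{eq:weight} in $D\setminus\xi$ to the part of $\eta$ after its first step. It shows that $w(\eta)F_{D\setminus\xi}(\eta)$ is the total weight of the $D$-paths from $v$ that avoid $\xi$ after time $0$ and have loop erasure $\eta$. Consequently,
\begin{align}
W(\cl{F},\xi)&=w(\xi)F(\xi)\;\EE\,\big|\{0\le t<\theta_\xi:\ \LE(S[0,t])\in\cl{F}\}\big| &&\text{for }\cl{F}\subseteq\cl{A},\label{eq:inner}\\
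W(\xi,\cl{E})&=w(\xi)F(\xi)\,\Pr(S_{\theta_\xi}\notin D) &&\text{for }\xi\in\cl{A}.\label{eq:exit}
\end{align}
We also use the martingale $|S_t-x|^2-t$. With $x=0$ it shows that, from any vertex of $D$, the expected time to leave $D$ is at most $(R+1)^2$.

\emph{Step 1: shortening an arm.} Fix an arm $\xi$ and write $\theta=\theta_\xi$. Let $\sigma$ be the time at which $S$ first leaves $B(v,\rho)$. Optional stopping gives
\[ \EE\min(\theta,\sigma)=\EE\,|S_{\min(\theta,\sigma)}-v|^2\ge\rho^2\Pr(\sigma<\theta). \]
By the strong Markov property at time $\sigma$,
\[ \EE\theta\le\EE\min(\theta,\sigma)+(R+1)^2\Pr(\sigma<\theta)\le\Big(1+\frac{(R+1)^2}{\rho^2}\Big)\EE\min(\theta,\sigma)\le C\,\EE\min(\theta,\sigma). \]
The expectation in \eqref{eq:inner} equals $\EE\theta$ for $\cl{F}=\cl{A}$, and is at least $\EE\min(\theta,\sigma)$ for $\cl{F}=\cl{S}$. Hence $W(\cl{A},\xi)\le C\,W(\cl{S},\xi)$. Summing over $\xi$,
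\begin{equation}\label{eq:short}
W(\cl{A},\cl{E})\le C\,W(\cl{S},\cl{E}),\qquad W(\cl{A},\cl{L})\le C\,W(\cl{S},\cl{L}).
\end{equation}

\emph{Step 2: letting the other arm escape.} For $\eta\in\cl{S}$, let $e(\eta)$ be the probability that $S_t\notin\eta$ for all $t\ge1$. Call a vertex \emph{far} if its distance from $v$ is at least $\kappa R=K\rho$. All vertices outside $D$ are far, since $v\in B(R/2)$ and $\kappa\le1/2$. By \eqref{eq:hit}, a walk from a far vertex never visits $B(v,\rho)$ with probability at least $1/2$. So $S$ reaches a far vertex before returning to $\eta$ with probability at most $2e(\eta)$. After that, it stays in $D$ for an expected time of at most $(R+1)^2$. By \eqref{eq:exit} and \eqref{eq:inner},
\begin{equation}\label{eq:escape}
W(\eta,\cl{E})\le2\,w(\eta)F(\eta)e(\eta),\qquad W(\eta,\cl{L})\le2(R+1)^2\,w(\eta)F(\eta)e(\eta).
\end{equation}

\emph{Step 3: counting initial segments.} Let $\gamma$ be the loop erasure of a walk from $0$ stopped on leaving $B(2R)$. Take $\eta\in\cl{S}$, and let $a$ be its last vertex. Let $\eta'$ be the reversal of $\eta$, translated by $-a$ so that it starts at $0$. Since $v$ is fixed, the map $\eta\mapsto\eta'$ is injective.

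The ball $D'=B(a,2R)$ contains $D$. Use translation invariance, \eqref{eq:weight}, and \eqref{eq:exit} in the domain $D'$. They give
\begin{align*}
\Pr(\gamma\text{ begins with }\eta')&=w(\eta)F_{D'}(\eta)\Pr(S\text{ leaves $D'$ before returning to }\eta)\\
&\ge w(\eta)F(\eta)e(\eta).
\end{align*}
Every $\eta'$ lies in $B(2R)$, and $\gamma$ has exactly $M_{2R}$ initial segments that lie in $B(2R)$. Therefore
\[ \sum_{\eta\in\cl{S}}w(\eta)F(\eta)e(\eta)\le\EE M_{2R}. \]
Together with \eqref{eq:short} and \eqref{eq:escape}, this proves both bounds.
\end{proof}

\end{document}
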